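# On the Distribution of the LASSO in High-Dimensional Fixed Designs, and the Donoho–Tanner Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the distribution of the LASSO when the design matrix is deterministic and the number of regressors diverges, possibly exceeding sample size. The main condition is that the powers of the Gram matrix are close to multiples of the identity in an averaged entrywise sense, with no rate required. For almost every signed arrangement of the coefficients, almost every component of the LASSO is asymptotically a soft-thresholded normal variable with a displaced mean. Threshold and variance depend on the design only through its spectrum. In the noiseless case we prove that exact recovery of randomly signed sparse vectors by $\ell_1$-minimization has the Donoho–Tanner phase transition for all unit-norm tight frames with coherence $O(n^{-1/2})$, and for randomly subsampled Hadamard and real Fourier matrices. This establishes, for signed real coefficients, the universality observed numerically by Donoho and Tanner (2009) and Monajemi et al. (2013) for such matrices.

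## 1 Introduction

The LASSO of Tibshirani (1996) is a standard estimator in regressions with many explanatory variables, but its distribution for a *given* design matrix is well understood only in special cases. Knight and Fu (2000) obtain its limit distribution when the number $p$ of regressors is fixed. Pötscher and Leeb (2009) study orthogonal designs, where each component is a soft-thresholded normal variable. They show that the resulting non-normality persists in large samples when the coefficients are comparable to their standard errors.

When $p$ is comparable to the sample size $n$, precise results have mostly relied on randomness of the design $X$. See Bayati and Montanari (2012), Miolane and Montanari (2021), and Celentano, Montanari, and Wei (2023) for Gaussian designs, Han and Shen (2023) for independent entries, and Gerbelot, Abbara, and Krzakala (2020) and Li and Sur (2023) for rotationally invariant designs. The work closest to ours is Dudeja, Sen, and Lu (2024), who allow deterministic designs with randomly signed columns. They need a strongly convex criterion, which excludes the LASSO when $p>n$. They also need all off-diagonal entries of all powers of $X^\top X$ to be at most $p^{-1/2+o(1)}$.

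There is a similar gap in the noiseless problem. For Gaussian $X$, exact recovery of a sparse vector by $\ell_1$-minimization has a sharp phase transition (Donoho (2006), Amelunxen et al. (2014)). The same transition occurs for independent entries (Bayati, Lelarge, and Montanari (2015), Oymak and Tropp (2018)). Donoho and Tanner (2009) observed it numerically for subsampled Fourier and Hadamard matrices, and Monajemi et al. (2013) for a range of deterministic frames. To our knowledge these observations have remained unproved. The standard guarantees for incoherent matrices and random supports stop at sparsity of order $n/\log p$ (Tropp (2008), Candès and Plan (2009)), whereas the transition occurs at sparsity proportional to $n$.

We address both problems. Theorem 7 gives the distribution of the LASSO for deterministic designs under a qualitative incoherence condition and without strong convexity. It describes the empirical distribution of the components and also their sampling distributions for a given parameter vector. The latter have the form found by Pötscher and Leeb (2009), apart from a displacement of the mean. As a consequence, intervals based on the debiased LASSO have correct coverage on average, while a positive fraction of them have coverage close to zero. Theorem 10 establishes the Donoho–Tanner transition for deterministic matrices.

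Following Bayati and Montanari (2012), we approximate the LASSO by an iteration, here that of Ma and Ping (2017) and Rangan, Schniter, and Fletcher (2019). Dudeja, Lu, and Sen (2023) and Wang, Zhong, and Fan (2024) analyze such iterations for structured matrices by moment expansions. Our proofs rest instead on three lemmas.

- Lemma 2 shows that Gaussian concentration can replace independence in proving asymptotic freeness. For independent or exchangeable diagonal entries see Tulino et al. (2010) and Anderson and Farrell (2014).
- Lemma 6 replaces strong convexity.
- Lemma 9 replaces the restricted isometry property, which can fail at the sparsity levels considered here.

Section 2 introduces the model. Section 3 constructs an approximate solution of the LASSO problem, from which Section 4 derives the distribution of the LASSO. Exact recovery is treated in Section 5, and Section 6 concludes.

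## 2 The Model and the Estimator

Consider
$$y=X\theta+\varepsilon,\qquad \varepsilon\sim N(0,\sigma^2I_n),$$
where $X$ is a deterministic $n\times p$ matrix, and put $Q=X^\top X$. All limits are for $p\to\infty$, with $\sigma>0$ and the tuning parameter $\lambda>0$ fixed. Projecting $y$ on the column space of $X$, we may assume $n\le p$. We write $\|\cdot\|$ for the Euclidean and operator norms, $Z$ for a standard normal variable, and $\Phi$ for its cdf. Positive constants $C,c$ do not depend on $p$. Scalar functions act on vectors componentwise.

The LASSO $\hat\theta$ is any measurable minimizer of $F(b)=\frac12\|y-Xb\|^2+\lambda\|b\|_1$. The vector
$$\hat v=\lambda^{-1}X^\top(y-X\hat\theta)$$
satisfies $|\hat v_j|\le1$, and $\hat v_j=\operatorname{sign}\hat\theta_j$ if $\hat\theta_j\neq0$. Hence $\hat\theta=S_\eta(\hat\theta+\eta\hat v)$ for every $\eta>0$, where $S_\eta(x)=\operatorname{sign}(x)(|x|-\eta)_+$. Being values of proximal maps, the fit $X\hat\theta$ and the residual are odd 1-Lipschitz functions of $y$. This remains true if a ridge penalty is added to $F$.

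**Assumption D.** The norms $\|Q\|$ are bounded. There is a compactly supported probability measure $\mu$ on $[0,\infty)$, not concentrated at zero, such that for every $r\in\mathbb N$
$$\frac1p\sum_{j,k}\Big((Q^r)_{jk}-\mathbf 1(j=k)\int s^r\,d\mu(s)\Big)^4\to0 .$$

It suffices that the largest term in this sum tends to zero, however slowly. For example, the assumption holds if $XX^\top=(p/n)I_n$, the columns have unit norm, $n/p\to\delta>0$, and the coherence $\max_{j\ne k}|Q_{jk}|$ tends to zero. Assumption D implies that $\mu$ is the limiting spectral distribution of $Q$.

**Assumption P.** The vector $\theta$ is independent of $\varepsilon$. It can be coupled with a vector $\theta'$ of i.i.d. copies of a symmetric variable $\Theta$, with $E\Theta^2<\infty$, so that $p^{-1}E\|\theta-\theta'\|^2\to0$.

This includes a uniformly chosen signed permutation of any deterministic vector whose absolute entries have an empirical distribution converging, with its second moment, to the law of $|\Theta|$. [Match order statistics to obtain the coupling.] A statement holding in probability then holds for all but a vanishing fraction of these signed permutations. We write $P_\theta$ and $E_\theta$ for probability and expectation given $\theta$.

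The limit distribution is governed by three scalars $\xi,\tau,\eta>0$. Define
$$\alpha=\int\frac{s}{s+\xi}\,d\mu,\qquad \kappa=\frac{\alpha\xi}{1-\alpha},\qquad m(s)=\frac{\kappa-s}{\alpha(s+\xi)},\qquad \ell(s)=\frac{\sigma\sqrt s}{\alpha(s+\xi)},$$
and put $\omega=\int m^2d\mu$ and $\nu=\int\ell^2d\mu$. From $\alpha(1-\alpha)m(s)=\alpha-s/(s+\xi)$ we get
$$\int m\,d\mu=0,\qquad \varrho:=\omega\alpha(1-\alpha)=1-\kappa\nu/\sigma^2<1. \tag{1}$$
Let $\phi(\vartheta,z)=S_\eta(\vartheta+z)-\vartheta-\alpha z$ and
$$\Psi(r)=\omega\,E[\phi(\Theta,Z_1)\phi(\Theta,Z_2)],$$
where $(Z_1,Z_2)$ is centered normal with variances $\tau^2$ and covariance $r$. Here and below, normal variables are independent of $\Theta$. The equations for $(\xi,\tau,\eta)$ are
$$P(|\Theta+\tau Z|>\eta)=\alpha,\qquad \tau^2=\Psi(\tau^2)+\nu,\qquad \kappa\eta=\lambda. \tag{2}$$
They are a reparameterization of the equations known for rotationally invariant designs. The first one gives
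$$E\,\partial_z\phi(\Theta,\tau Z)=0,\qquad E\,[\partial_z\phi(\Theta,\tau Z)]^2=\alpha(1-\alpha). \tag{3}$$

Since $\Psi'(r)=\omega E[\partial_z\phi(\Theta,Z_1)\,\partial_z\phi(\Theta,Z_2)]$, the function $\Psi$ is $\varrho$-Lipschitz. At a solution of (2) it maps $[0,\tau^2]$ into $[0,\tau^2-\nu]$. We let $q$ be its unique fixed point and set $\tau_0^2=\tau^2-q>0$.

**Proposition 1.** *The system (2) has a solution.*

**Proof.** The first equation defines $\eta$ as a continuous function of $(\xi,\tau)$. We have $|E[\phi(\Theta,\tau Z)\mid\Theta]|\le|\Theta|$. The Gaussian Poincaré inequality, applied given $\Theta$, and (3) therefore yield $\Psi(\tau^2)\le\varrho\tau^2+\omega E\Theta^2$. Thus $\tau^2-\Psi(\tau^2)-\nu$ is nonpositive at $\tau^2=\nu$ and nonnegative for
$$\tau^2\ge\tau_+^2:=(\omega E\Theta^2+\nu)/(1-\varrho).$$

Suppose $\xi\le1$, so that $\alpha$ is bounded away from zero. By (1),
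$$\tau_+^2\le\frac{E\Theta^2}{\xi\int s(s+\xi)^{-2}d\mu}+\frac{\sigma^2}{\kappa}\le \frac C\xi .$$
Fix $\tau_1>0$ and let $\tau\ge\tau_1$. Chebyshev's inequality bounds $\eta/\tau$. The density of $\Theta/\tau+Z$ is bounded below on compact sets, uniformly in $\tau\ge\tau_1$, so $1-\alpha\ge c\eta/\tau$. Hence
$$\kappa\eta\le C\xi\tau\le C\sqrt\xi\qquad(\xi\le1,\ \tau_1\le\tau\le\tau_+). \tag{4}$$

By the Cauchy–Schwarz inequality, $\nu\ge\sigma^2/\int s\,d\mu$ for all $\xi$. So (4) gives $\kappa\eta<\lambda$ for small $\xi$ and all $\tau^2\in[\nu,\tau_+^2]$. As $\xi\to\infty$ we have $\kappa\to\int s\,d\mu$ and $P(\tau|Z|>\eta)\le\alpha\to0$, so that $\kappa\eta\to\infty$ uniformly in $\tau^2\ge\nu$. The Poincaré–Miranda theorem, applied on a region $\{\xi_1\le\xi\le\xi_2,\ \nu\le\tau^2\le\tau_+^2\}$, completes the proof. ∎

In Sections 3 and 4 we impose Assumptions D and P and fix a solution of (2).

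## 3 An Approximate Solution of the LASSO Problem

We use three standard facts about a standard normal vector $G$ of any dimension (Pisier (1986), Nourdin and Peccati (2012)). Let $G_r=rG+\sqrt{1-r^2}\,G'$ with $G'$ an independent copy. For Lipschitz functions,
$$\operatorname{Cov}(f_1(G),f_2(G))=\int_0^1E\langle\nabla f_1(G_r),\nabla f_2(G)\rangle\,dr. \tag{5}$$
Moreover, $E|f-Ef|^4\le CE\|\nabla f\|^4$, and $Ee^{f-Ef}\le e^{L^2/2}$ if $f$ is $L$-Lipschitz.

We call a random vector $Y$ *$L$-subgaussian* if $Ee^{\langle w,Y\rangle}\le e^{L^2\|w\|^2/2}$ for all $w$. A centered $L$-Lipschitz function of $G$ has this property.

### 3.1 Products of incoherent and diagonal matrices

For a random $p\times p$ matrix put $[A]_r=(p^{-1}E\sum_{j,k}|A_{jk}|^r)^{1/r}$. If $\|A\|\le K$, then
$$[A]_4\le K,\qquad [A]_4^2\le K[A]_2 . \tag{6}$$
By polynomial approximation, Assumption D gives $[f(Q)-(\int f\,d\mu)I]_4\to0$ for every continuous $f$.

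**Lemma 2.** *Let $A_0,\dots,A_k$ be deterministic matrices with bounded norms and $[A_i]_4\to0$. Let $D_i=\operatorname{diag}(d_i(G))$, where the entries and the Lipschitz constants of the $\mathbb R^p$-valued maps $d_i$ are bounded uniformly in $p$, and $[ED_i]_2\to0$. Then $W=A_0D_1A_1\cdots D_kA_k$ satisfies $[W]_4\to0$.*

**Proof.** By (6) we may assume $ED_i=0$. We use induction on $k$, the case $k=0$ being trivial.

For the mean, write $W=A_0D_1W'$. For $i\ge2$ write $W'=U_iD_iV_i$ with $U_i=A_1D_2\cdots A_{i-1}$. Applying (5) entrywise gives
$$E[D_1W']=\sum_{i=2}^k\int_0^1E[(\Gamma_i\circ U_i)V_i]\,dr,\qquad \Gamma_i=\nabla d_1(G_r)\nabla d_i(G)^\top,$$
where $\circ$ is the entrywise product. The norms of $\Gamma_i$ and $V_i$ are bounded, and $[\Gamma_i\circ U_i]_2\le[\Gamma_i]_4[U_i]_4\to0$ by induction. Hence $[EW]_2\to0$, and $[EW]_4\to0$ by (6).

For the fluctuations, write $W=UD_iV$. The contribution of $D_i$ to $\nabla W_{jj'}$ has squared norm at most $C\sum_lU_{jl}^2V_{lj'}^2$. By the Cauchy–Schwarz inequality,
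$$\sum_{j,j'}\Big(\sum_lU_{jl}^2V_{lj'}^2\Big)^2\le\|V\|^2\sum_{j,j',l}U_{jl}^4V_{lj'}^2\le\|V\|^4\sum_{j,l}U_{jl}^4 .$$
Since $[U]_4\to0$ by induction, the fourth-moment Poincaré inequality gives $[W-EW]_4\to0$. ∎

### 3.2 A smooth iteration

Let $\varphi_0,\varphi_1,\dots$ be odd $C^2$ functions on $\mathbb R^2$ with bounded first and second derivatives. An *input* is a triple $(x,g,g^*)$ of independent $N(0,I_p)$ vectors. It generates
$$z^0=\tau g^*,\qquad u^t=\varphi_t(x,z^t),\qquad z^{t+1}=m(Q)u^t+\ell(Q)g. \tag{7}$$

The induction below needs several correlated inputs at once. A *family* is a finite set of inputs $(x^a,g^a,g^{*a})$ built from three independent groups of i.i.d. $N(0,I_p)$ vectors. Each $x^a$ is a linear combination of the first group, each $g^a$ of the second, and each $g^{*a}$ of the third, with coefficients not depending on $p$. We stack all underlying vectors into $G$.

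With a family we associate centered jointly normal scalars $\mathsf X^a$ and $Z^{t,a}$. The $\mathsf X^a$ and $Z^{0,a}$ are distributed as the first coordinates of the $x^a$ and $z^{0,a}$. The $Z^{t,a}$ with $t\ge1$ are independent of these and satisfy
$$EZ^{t+1,a}Z^{t'+1,a'}=\omega E[\varphi_t(\mathsf X^a,Z^{t,a})\varphi_{t'}(\mathsf X^{a'},Z^{t',a'})]+\nu\,Eg^a_1g^{a'}_1 . \tag{8}$$
We assume
$$E\,\partial_z\varphi_t(\mathsf X,Z^t)=0\quad\text{for all }t. \tag{9}$$

Fix $t$. Let $V_j$ collect the $x_j^a$ and the $z_j^{t',a}$ with $t'\le t$, and let $V$ collect their scalar counterparts. A *matrix letter* is $f(Q)$ with $f$ continuous; it is centered if $\int f\,d\mu=0$. A *diagonal letter* is $\operatorname{diag}(f(V_j))$ with $f$ bounded and Lipschitz; it is centered if $Ef(V)=0$. A *reduced word* is a nonempty product of centered letters of alternating types. We write $W_1$ for the Wasserstein distance and $\mathcal L$ for laws.

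**Proposition 3.** *For every family and every $t$ the following hold.*

1. *$p^{-1}\sum_jW_1(\mathcal L(V_j),\mathcal L(V))\to0$ and $p^{-1}\sum_jEV_jV_j^\top\to EVV^\top$.*
2. *$p^{-1}E|\operatorname{tr}W|\to0$ for every reduced word $W$.*
3. *Let $q_t=EZ^{t,1}Z^{t,2}$ for two inputs that share $x$ and are otherwise independent. Then*
$$p^{-1}\sum_jE\,W_1\big(\mathcal L(z_j^t\mid x),\,N(E[z^t_j\mid x],\,E(Z^t)^2-q_t)\big)\to0 .$$

**Proof.** We use induction on $t$, for all families simultaneously. Parts 1 and 3 are trivial for $t=0$. Assume part 1 at time $t$.

*Words.* The iterates are Lipschitz functions of $G$, uniformly in $p$. By part 1, a centered diagonal letter $D$ satisfies $[ED]_2\to0$. Multiplication by a bounded diagonal matrix increases $[\cdot]_4$ by at most a constant factor. Lemma 2 therefore gives
$$[W]_4\to0\quad\text{for every reduced word containing a matrix letter.} \tag{10}$$
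This proves part 2 for such words. For a single diagonal letter, part 2 follows from $[ED]_2\to0$ and the Poincaré inequality.

*Jacobians.* Let $\mathcal M$ be the linear span of $I$ and the reduced words beginning with a matrix letter. Define $\mathcal D$ in the same way with diagonal letters. Let $\partial$ denote the $p\times p$ Jacobian with respect to one underlying vector. For constants $c',c''$,
$$\partial u^{t'}=c'\operatorname{diag}(\partial_x\varphi_{t'})+D_{t'}\,\partial z^{t'},\qquad \partial z^{t'+1}=m(Q)\,\partial u^{t'}+c''\ell(Q),$$
where $D_{t'}=\operatorname{diag}(\partial_z\varphi_{t'})$. Both $D_{t'}$ and $m(Q)$ are centered, by (9) and (1). Hence $\partial u^{t'}\in\mathcal D$ for $t'\le t$, and $\partial z^{t'}\in\mathcal M$ for $t'\le t+1$.

For $B,B'\in\mathcal M$, the product $BB'^\top$ is a constant multiple of $I$ plus a combination of reduced words containing a matrix letter. It suffices to check this when $B$ and $B'$ are words or $I$. It is clear if one of them is $I$, or if their last letters have different types. Otherwise, write the product of the two last letters as a centered letter plus a constant. The centered letter gives a reduced word containing a matrix letter. The constant gives a shorter product of the same form, and the claim follows by induction on the length.

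*Normality.* Extend $V_j$ to time $t+1$. It is an odd function of $G$, so it is centered. Put $\Gamma_j(r)=\nabla V_j(G_r)\nabla V_j(G)^\top$. The inputs built from $G$ and from $G_r$ together form a family, to which the induction hypothesis applies. Each entry of $\Gamma_j(r)$ is a sum of $(j,j)$ entries of products $BB'^\top$ as above. By (10), there is a constant matrix $\Sigma(r)$ with
$$p^{-1}\sum_jE\|\Gamma_j(r)-\Sigma(r)\|\to0 .$$
By (5) and dominated convergence, the averaged covariance matrices of the $V_j$ converge to $\Sigma=\int_0^1\Sigma(r)\,dr$.

Let $\bar V\sim N(0,\Sigma)$ be independent of $G$. Differentiating $Ef(\sqrt w\,V_j+\sqrt{1-w}\,\bar V)$ in $w$ and using (5) gives the usual Stein bound (cf. Chatterjee (2009))
$$|Ef(V_j)-Ef(\bar V)|\le C\|\nabla^2f\|_\infty\int_0^1E\|\Gamma_j(r)-\Sigma(r)\|\,dr .$$
Smoothing Lipschitz test functions yields part 1 with $\bar V$ in place of $V$.

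*Covariances.* For an underlying vector of the first group, $\partial z^{t+1}=m(Q)\,\partial u^t$ is a combination of reduced words. Hence the limits of $z^{t+1,a}$ and $x^{a'}$ are uncorrelated.

Next let $w,w'$ be centered vectors whose Jacobians lie in $\mathcal D$. If $A$ is a centered matrix letter and $B,B'\in\mathcal D$, then $B^\top AB'$ is a combination of reduced words. By (5) and part 2,
$$p^{-1}E\langle w,f(Q)w'\rangle=\Big(\int f\,d\mu\Big)\,p^{-1}E\langle w,w'\rangle+o(1).$$
This applies to the vectors $u^{t',a}$, $g^a$, and $g^{*a}$. Also $p^{-1}E\langle u^{t',a},g^{a'}\rangle\to0$, since $D_{t'}\partial z^{t'}$ is a combination of reduced words. Substituting (7) now gives (8), and shows that the limits of $z^{t+1,a}$ and $z^{0,a'}$ are uncorrelated. Thus $\bar V$ and $V$ have the same law.

Finally, repeat the normality argument conditionally on $x$, interpolating only in $(g,g^*)$. The two inputs again form a family, so the conditional variances converge on average to a constant. By part 1 that constant is $E(Z^{t+1})^2-q_{t+1}$. This proves part 3. ∎

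### 3.3 The approximate solution

Call a pair $(\gamma,c_0)$ *admissible* if $0<\gamma\le1/4$, the number $c_0>0$ is not an atom of $\mu$, and
$$\Delta:=\mu((c_0,\infty))-P(|\Theta+\tau Z|\ge(1-2\gamma)\eta)>0 .$$
Such pairs exist because $\alpha<\mu((0,\infty))$. Fix one, and fix $0<c_1\le c_0\Delta^2/2$. For $v\in\mathbb R^p$ let
$$J(v)=\{j:|v_j|\ge1-2\gamma\},$$
and let $\mathcal N(v)$ be the number of eigenvalues below $c_1$ of the principal submatrix of $Q$ indexed by $J(v)$.

**Proposition 4.** *Let $g^*\sim N(0,I_p)$ be independent of $(\theta,\varepsilon)$. There is a function $z$ of $(\theta,\varepsilon,g^*)$ with $E\|z\|^2=O(p)$ for which the following hold, where*
$$b=S_\eta(\theta+z),\qquad v=(\theta+z-b)/\eta,\qquad B=E_\theta z .$$

1. *$p^{-1}E\|X^\top(y-Xb)-\lambda v\|^2\to0$.*
2. *Let $f$ be bounded and Lipschitz, and put $\bar f=Ef(\Theta,\tau Z)$. Then $p^{-1}\sum_jf(\theta_j,z_j)\to\bar f$ in probability, and $p^{-1}\sum_j|Ef(\theta_j,z_j)-\bar f|\to0$.*
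3. *$p^{-1}\sum_jE\,W_1(\mathcal L(z_j\mid\theta),N(B_j,\tau_0^2))\to0$.*
4. *$E\mathcal N(v)=o(p)$.*

**Proof.** Set $z^0=\tau g^*$ and
$$z^{t+1}=m(Q)\phi(\theta,z^t)+\alpha^{-1}(Q+\xi I)^{-1}X^\top\varepsilon .$$
On an enlarged probability space the last term equals $\ell(Q)g$, and $\theta'=\chi_0(x)$, for an input $(x,g,g^*)$ and an odd function $\chi_0$. Here $(g,g^*)$ is independent of $(\theta,x)$.

*Smoothing.* Given $\beta>0$, choose an odd, smooth, compactly supported $\chi$ with $E(\chi(Z)-\chi_0(Z))^2\le\beta^2$. Choose an odd mollification $\tilde S$ of $S_\eta$ with $\|\tilde S-S_\eta\|_\infty\le\beta$. Consider (7) with
$$\varphi_t(x,z)=\tilde S(\chi(x)+z)-\chi(x)-\alpha_tz,\qquad \alpha_t=\frac{E[Z^t\tilde S(\chi(\mathsf X)+Z^t)]}{E(Z^t)^2}.$$
Then (9) holds by integration by parts.

Let $\beta\to0$. Induction on $t$, using (2) and (8), gives $E(Z^t)^2\to\tau^2$ and $\alpha_t\to\alpha$. The covariances converge to those obtained from (8) with $\phi(\chi_0(\cdot),\cdot)$ in place of $\varphi_t$. Since $\phi$ is Lipschitz, the same induction shows that the smoothed iterate $\tilde z^t$ satisfies
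$$\lim_{\beta\to0}\limsup_p\,p^{-1}E\|z^t-\tilde z^t\|^2=0 .$$
Proposition 3 thus gives part 2 for each $z^t$, as well as $p^{-1}E\|z^t\|^2\to\tau^2$. It also g\ives part 3 for $z^t$ with variance $\tau^2-q_t$, where $q_0=0$ and $q_{t+1}=\Psi(q_t)$. Note that $q_t\to q$.

*Stationarity.* The limiting covariance $r_t$ of $z^t$ and $z^{t+1}$ satisfies $r_0=0$ and $r_{t+1}=\Psi(r_t)+\nu$. As $\Psi$ is a contraction, $r_t\to\tau^2$. Define $b^t$ and $v^t$ from $z^t$ as in the statement. Using $\lambda=\kappa\eta$ and $\kappa(1-\alpha)=\alpha\xi$, we find
$$X^\top(y-Xb^t)-\lambda v^t=\alpha(Q+\xi I)(z^{t+1}-z^t).$$
The limit superior in part 1, for $z^t$, is therefore at most $C(\tau^2-r_t)$.

*Small eigenvalues.* Let $\Pi_1$ be the coordinate projection on $J(v^t)$, and let $\Pi_2=\mathbf 1(Q>c_0)$. Their normalized traces converge to numbers $\pi_1$ and $\pi_2=\pi_1+\Delta$. The limit laws have no atoms at the cut-offs, so both projections can be approximated in $[\cdot]_2$ by letters of norm at most one. By part 2 of Proposition 3, their mixed moments converge to those of two free projections with traces $\pi_1<\pi_2$.

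For such projections, the spectral law of $\Pi_1\Pi_2\Pi_1$ has mass $1-\pi_1$ at zero and the remaining mass in $[r_-,1]$, where
$$r_-=\big(\sqrt{\pi_2(1-\pi_1)}-\sqrt{\pi_1(1-\pi_2)}\big)^2\ge\Delta^2 ;$$
see Voiculescu, Dykema, and Nica (1992, Example 3.6.7). The mass at zero is accounted for by the kernel of $\Pi_1$. Since $Q\succeq c_0\Pi_2$, part 4 holds for $v^t$.

Now take $z=z^{t_p}$ with $t_p\to\infty$ sufficiently slowly. ∎

## 4 The Distribution of the LASSO

If $F$ were uniformly strongly convex, part 1 of Proposition 4 would imply that $b$ is close to $\hat\theta$. Under Assumption D, however, $X$ can have very sparse null vectors, and we have no useful bound on $\|\hat\theta\|$. We compare the fitted values first and the coefficients afterwards.

### 4.1 Fitted values

**Lemma 5.** *Each of $E\|X(\hat\theta-b)\|^2$, $E\|\hat v-v\|^2$, and $E\mathcal N(\hat v)$ is $o(p)$.*

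**Proof.** Put $e=X^\top(y-Xb)-\lambda v$. Choose positive $r=r_p\to0$ with $E\|e\|^2\le r^2p$, and let $b_r$ minimize $F+\frac r2\|\cdot\|^2$. Since $v$ is a subgradient of $\|\cdot\|_1$ at $b$, monotonicity of subgradients gives
$$\|X(b-b_r)\|^2+r\|b-b_r\|^2\le\|rb-e\|\,\|b-b_r\| .$$
Hence $E\|X(b-b_r)\|^2\le E\|rb-e\|^2/(4r)=o(p)$.

We next show $E\|X(\hat\theta-b_r)\|^2=o(p)$. Both fits are 1-Lipschitz in $y$, so by approximation it suffices to treat $\theta=\chi(x)$ with $\chi$ odd and Lipschitz. Both fits have norm at most $\|y\|$, so it also suffices to prove convergence in probability.

The residual $w=y-Xb_r$ is now $C$-subgaussian. Let $\Pi_T$ project on the span of the columns indexed by $T$. A union bound shows that, with probability tending to one,
$$\|\Pi_Tw\|^2\le C|T|\log(\mathrm ep/|T|)\quad\text{for all nonempty }T .$$
We may also assume $\|y\|^2\le Cp$. Comparison with the zero vector then gives $\|\hat\theta\|_1+r\|b_r\|^2\le Cp$.

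We have $X^\top w=\lambda v_r+rb_r$ with $v_r$ a subgradient of $\|\cdot\|_1$ at $b_r$. Expand the inequality $F(\hat\theta)\le F(b_r)$ and split $\hat\theta=\hat\theta_T+\hat\theta_{T^c}$. This gives
$$\begin{aligned}\tfrac12\|X(\hat\theta-b_r)\|^2&\le\langle w,X\hat\theta_T\rangle+r\langle b_r,\hat\theta_{T^c}\rangle\\&\le C\|\Pi_Tw\|\big(\sqrt p+\|\hat\theta_{T^c}\|\big)+C\sqrt{rp}\,\|\hat\theta_{T^c}\| .\end{aligned} \tag{11}$$

Let $a_1\ge a_2\ge\cdots$ be the ordered values $|\hat\theta_j|$. Given $\beta\in(0,1)$, choose $\beta'>0$ so small that, for large $p$,
$$\sum_{\beta'p\le k\le\beta p}\frac1{k\log(\mathrm ep/k)}\ge\frac1\beta .$$
Because $\sum_ka_k\le Cp$, some $k$ in this range satisfies $a_kk\log(\mathrm ep/k)\le C\beta p$. Let $T$ index the $k$ largest entries. Then $\|\hat\theta_{T^c}\|^2\le Cpa_k$ and $a_k\le C/\beta'$. The right side of (11) is thus at most
$$Cp\big(\sqrt{\beta\log(\mathrm e/\beta)}+\sqrt{r/\beta'}\big).$$
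Letting $p\to\infty$ and then $\beta\to0$ proves the first assertion.

The second assertion follows from $\lambda(\hat v-v)=Q(b-\hat\theta)+e$. Together with part 2 of Proposition 4, it shows that $J(\hat v)$ and $J(v)$ differ in $o(p)$ indices in expectation. Eigenvalue interlacing gives the third assertion. ∎

### 4.2 Approximate null vectors

Lemma 5 leaves $o(p)$ small eigenvalues, and a single one could make $\hat\theta-b$ large in many coordinates. The next lemma excludes this. The idea is that an approximate null vector has a short description given a slightly perturbed copy of the data. It therefore cannot avoid the coordinates at which $|\hat v_j|$ happens to be small.

**Lemma 6.** *Let $X$ be any matrix, and let $0<\gamma\le1/4$, $c_1>0$, $L\ge1$, and $0<\beta\le1/10$. Let $v=v(G)$ be $L$-Lipschitz and $h=h(G)$ measurable, both with values in $\mathbb R^p$. Suppose*
$$E\mathcal N(v)\le\beta p,\qquad E\,\#\{j:h_j\ne0,\ |v_j|<1-\gamma\}\le\beta p,\qquad E\|Xh\|^2\le c_1\beta p .$$
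*Then, with an absolute constant $C$,*
$$\frac1p\sum_jE[\min(|h_j|,1)]\;E[(1-\gamma-|v_j|)_+]\le\frac{CL^2}{\gamma}\sqrt\beta\,\log\frac1\beta .$$

**Proof.** Put $w_j=\min(|h_j|,1)$ and $d_j=(1-\gamma-|v_j|)_+$. By the second hypothesis, $E\langle w,d\rangle\le\beta p$. It remains to bound $E\langle w,Ed-d\rangle$.

*A perturbed copy.* Let $\psi=\gamma/(L\sqrt{2\log(1/\beta)})$ and $\bar G=G\cos\psi+G'\sin\psi$. Define $Uf(G)=E[f(\bar G)\mid G]$. The operator $U$ contracts Lipschitz constants, and $L^2$ norms of centered functions, by the factor $\cos\psi$. Hence
$$f=\sum_{i\ge0}U^{2i}(Ed-d)$$
is well defined and $(L/\sin^2\psi)$-Lipschitz. Put $Y=f(G)-Uf(\bar G)$. Then $E[Y\mid G]=Ed-d$, so
$$E\langle w,Ed-d\rangle=E\langle w,Y\rangle .$$
Given $\bar G$, the vector $G$ is normal with mean $\bar G\cos\psi$ and covariance matrix $\sin^2\psi\cdot I$. Thus $Y$ is conditionally centered and $\Lambda$-subgaussian, where $\Lambda=L/\sin\psi$. In particular $E\|Y\|^2\le p\Lambda^2$.

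*A short description of $w$.* Integrate $\nabla v_j$ along the rotation from $G$ to $\bar G$, noting that position and velocity are independent at each angle. By Jensen's inequality, $v_j(G)-v_j(\bar G)$ is $L\psi$-subgaussian. It therefore exceeds $\gamma$ in absolute value with probability at most $2\beta$.

Let $\bar J=J(v(\bar G))$ and $T=\operatorname{supp}(h)\setminus\bar J$. Then $E|T|\le3\beta p$, and the Shannon entropy of $T$ is at most $Cp\beta\log(1/\beta)$.

Consider the principal submatrix of $Q$ indexed by $\bar J\cup T$. Let $\mathcal V$ be the span of its eigenvectors with eigenvalue below $c_1$, and let $k=\dim\mathcal V$. Interlacing gives $k\le\mathcal N(v(\bar G))+|T|$, so $Ek\le4\beta p$. The projection $h^0$ of $h$ on $\mathcal V$ satisfies $\|h-h^0\|^2\le\|Xh\|^2/c_1$. With $w_j^0=\min(|h^0_j|,1)$, this gives
$$E\langle w-w^0,Y\rangle\le p\Lambda\sqrt\beta . \tag{12}$$

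Write $w^0=\int_0^1I_s\,ds$, where $I_s$ is the indicator vector of $\{j:|h_j^0|>s\}$. As $u$ ranges over $\mathcal V$, the sets $\{j:u_j>s\}$ form a class of Vapnik–Chervonenkis dimension at most $k$. By Sauer's lemma, $I_s$ takes at most $(\mathrm ep/k)^{2k}$ values given $(\bar G,T)$. By concavity, the conditional entropy of $I_s$ given $\bar G$ satisfies
$$H(I_s\mid\bar G)\le Cp\beta\log(1/\beta).$$

*Conclusion.* We use the information bound of Russo and Zou (2020). Let $\pi$ be the conditional mass function of $I_s$. For $r>0$, Jensen's inequality gives
$$E[r\langle I_s,Y\rangle+\log\pi(I_s)\mid\bar G]\le\log\sum_i\pi(i)E[e^{r\langle i,Y\rangle}\mid\bar G]\le r^2\Lambda^2p/2 .$$
Taking expectations and optimizing over $r$ yields $E\langle I_s,Y\rangle\le\Lambda\sqrt{2pH(I_s\mid\bar G)}$. Integrate over $s$, add (12), and use $\Lambda\le C\gamma^{-1}L^2\sqrt{\log(1/\beta)}$. ∎

### 4.3 Asymptotic distributions

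Let $\tilde\theta=\hat\theta+\eta\hat v$ denote the debiased LASSO, so that $\hat\theta=S_\eta(\tilde\theta)$.

**Theorem 7.** *Under Assumptions D and P, the solution of (2) is unique, and the following limits hold in probability.*

1. *The empirical distribution of the pairs $(\theta_j,\tilde\theta_j)$ converges weakly to the law of $(\Theta,\Theta+\tau Z)$. In particular, that of $(\theta_j,\hat\theta_j)$ converges to the law of $(\Theta,S_\eta(\Theta+\tau Z))$, and the proportion of selected regressors converges to $\alpha$.*
2. *There are numbers $B_j=B_j(\theta)$ such that*
$$\frac1p\sum_j\sup_x\Big|P_\theta(\tilde\theta_j-\theta_j\le x)-\Phi\Big(\frac{x-B_j}{\tau_0}\Big)\Big|\to0 .$$
*In the same sense, $P_\theta(\hat\theta_j-\theta_j\le x)$ is approximated by*
$$\Phi\Big(\frac{x+\eta-B_j}{\tau_0}\Big)\mathbf 1(x\ge-\theta_j)+\Phi\Big(\frac{x-\eta-B_j}{\tau_0}\Big)\mathbf 1(x<-\theta_j). \tag{13}$$
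3. *The empirical distribution of $(\theta_j,B_j)$ converges weakly to the law of $(\Theta,\sqrt q\,Z)$.*

**Proof.** Take $z,b,v,B$ from Proposition 4. Apply Lemma 6 conditionally on $\theta$, with $G=(\varepsilon/\sigma,g^*)$, the Lipschitz map $\hat v$, and $h=\hat\theta-b$.

If $h_j\ne0$ and $|\hat v_j|<1-\gamma$, then $b_j\neq0$. This forces $|v_j|=1$ and $|\hat v_j-v_j|>\gamma$. By Lemma 5 and Markov's inequality, the hypotheses of Lemma 6 therefore hold with some $\beta_p\to0$, for a set of $\theta$ whose probability tends to one.

Let $f(w)=E(1-\gamma-|w+\tau_0Z|/\eta)_+$. By Lemma 5 and part 3 of Proposition 4,
$$p^{-1}\sum_jE\big|E_\theta(1-\gamma-|\hat v_j|)_+-f(\theta_j+B_j)\big|\to0 .$$
The function $f$ is positive and continuous, and $E\|\theta+B\|^2=O(p)$. Lemma 6 thus gives $p^{-1}\sum_jE\min(|h_j|,1)\to0$. Since $\theta+z=b+\eta v$, we conclude that
$$p^{-1}\sum_jE\min(|\tilde\theta_j-\theta_j-z_j|,1)\to0 .$$

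Parts 1 and 2 now follow from Proposition 4. [The supremum over $x$ is controlled because $\tau_0>0$, and (13) follows from $\hat\theta=S_\eta(\tilde\theta)$.] For part 3, these results give, for all real $r,s$,
$$e^{-r^2\tau_0^2/2}\,\frac1p\sum_je^{is\theta_j+irB_j}=E_\theta\Big[\frac1p\sum_je^{is\theta_j+irz_j}\Big]+o_P(1)\to e^{-r^2\tau^2/2}Ee^{is\Theta}.$$

Finally, the limiting empirical law of $(\theta_j,\hat\theta_j,\hat v_j)$ does not depend on the chosen solution. It determines $\alpha$, hence $\xi$ and $\eta=\lambda/\kappa$, and then $\tau$. ∎

For $Q=I$ we have $m(1)=0$, and hence $\tau_0=\tau=\sigma$, $\eta=\lambda$, and $B=0$. Formula (13) is then the finite-sample cdf of the soft-thresholding estimator in Pötscher and Leeb (2009). For other designs satisfying Assumption D, the shape of this distribution survives, although a regressor's many small correlations with the others have a combined effect of order one. That effect changes the threshold and the variance, and it displaces the mean.

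The displacement matters for inference. Suppose $\sigma$ is known, and let $\hat\alpha$ be the proportion of selected regressors. Compute $\hat\xi,\hat\kappa,\hat\omega,\hat\nu$ from $\hat\alpha$ and the spectrum of $Q$, using the definitions in Section 2. Put
$$\hat\eta=\frac\lambda{\hat\kappa},\qquad \hat\tau^2=\frac{\hat\omega\hat\eta^2\|\hat v\|^2/p+\hat\nu}{1+\hat\omega(1-\hat\alpha)^2}.$$
For $r>0$ let $I_j$ be the interval $\hat\theta_j+\hat\eta\hat v_j\pm r\hat\tau$. Intervals of this kind were proposed by Li and Sur (2023) for rotationally invariant designs.

**Corollary 8.** *The proportion of indices with $\theta_j\in I_j$ converges in probability to $2\Phi(r)-1$. Suppose that $\mu$ is not a pointmass and that $\Theta$ is not identically zero. Then for every $\beta>0$ there is a $c>0$ such that, with probability tending to one, at least $cp$ indices satisfy $P_\theta(\theta_j\in I_j)<\beta$.*

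**Proof.** By Theorem 7, $\hat\alpha$ is consistent. By the same theorem and (3),
$$\eta^2\|\hat v\|^2/p\to E[(1-\alpha)\tau Z-\phi(\Theta,\tau Z)]^2=(1-\alpha)^2\tau^2+E\phi(\Theta,\tau Z)^2 .$$
Together with (2), this shows that $\hat\eta$ and $\hat\tau$ are consistent, which gives the first claim. Under the additional conditions, $\Psi(0)=\omega E(E[\phi\mid\Theta])^2>0$, so $q>0$. The second claim then follows from parts 2 and 3 of Theorem 7, by considering indices with large $|B_j|$. ∎

## 5 Exact Recovery in the Absence of Noise

We now consider the problem
$$\text{minimize }\|b\|_1\quad\text{subject to}\quad Xb=X\theta . \tag{14}$$
It depends on $X$ only through the orthogonal projection $\Pi$ on the row space. We therefore normalize $X$ to have orthonormal rows, so that $Q=\Pi$.

**Assumption E.** There are numbers $\delta_p\to\delta\in(0,1)$ such that $A=\Pi-\delta_pI$ satisfies
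$$\max_k\sum_jA_{jk}^4=O(1/p).$$

This implies Assumption D, with $\mu$ the Bernoulli law of mean $\delta$. It covers the following two classes.

- *Unit-norm tight frames with coherence $O(n^{-1/2})$ and $n/p\to\delta$.* Examples are all real equiangular tight frames, such as the Paley frames, and the concatenation of the identity with a Hadamard or cosine matrix.
- *Random subsets of $n\sim\delta p$ rows of an orthogonal matrix $U$ with entries $O(p^{-1/2})$.* Here the assumption holds with probability tending to one. [Select rows by independent Bernoulli$(n/p)$ variables $\zeta_i$, so that $A_{jk}=\sum_i(\zeta_i-n/p)U_{ij}U_{ik}$. The $\ell_4$-norm of a column has mean $O(p^{-1/4})$, and it is convex and $O(p^{-1/2})$-Lipschitz in $\zeta$. By Talagrand's inequality it exceeds $Cp^{-1/4}$ with probability at most $Ce^{-c\sqrt p}$. Take a union bound and condition on $\sum_i\zeta_i=n$.]

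The Donoho–Tanner curve, as a function of the proportion $\rho$ of nonzero coefficients, is
$$\delta^*(\rho)=\min_{a\ge0}\big\{\rho(1+a^2)+(1-\rho)E(|Z|-a)_+^2\big\}.$$

Theorem 7 ignores $o(p)$ coordinates, whereas exact recovery can fail because of a single sparse null vector. The next lemma controls the large entries of all null vectors. Its proof uses Maurey's empirical method, as in Rudelson and Vershynin (2008). Let $\mathcal H=\{h:Xh=0,\ \|h\|_1\le p\}$.

**Lemma 9.** *Under Assumption E, let $Y$ be $L$-subgaussian, with $L\ge1$ and $|Y_j|\le1$. Then, for large $p$ and all $K\ge2$,*
$$E\sup_{h\in\mathcal H}\Big|\sum_jY_j(h_j-K)_+\Big|\le CLK^{-1/10}p .$$

**Proof.** Write $|h|_4=(p^{-1}\sum_jh_j^4)^{1/4}$. Every $h\in\mathcal H$ satisfies $h=-Ah/\delta_p$. It thus lies in the convex hull of $0$ and the vectors $\pm pA_{\cdot k}/\delta_p$, each of which has $|\cdot|_4\le C\sqrt p$. In particular $\|h\|_\infty\le Cp^{3/4}$.

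Let $1\le r\le\sqrt p$ and $N=\lceil p/r^2\rceil$. Average $N$ independent draws from a distribution on these $2p+1$ vectors that has mean $h$. The average $\bar h$ satisfies $E|\bar h-h|_4^4\le Cp^2/N^2\le Cr^4$. There are at most $\binom{2p+N}{N}$ such averages. Hence $\mathcal H$ contains a $Cr$-net for $|\cdot|_4$ whose log-cardinality is at most $Cpr^{-2}\log(2r)$.

For $2\le M\le Cp^{3/4}$ put $f_M(x)=\min((x-M)_+,M)$, and use this net with $r=M^{5/8}$. For $h,h'\in\mathcal H$, the vector $f_M(h)-f_M(h')$ has at most $2p/M$ nonzero entries. By Hölder's inequality, replacing $h$ by its nearest net point changes $\langle Y,f_M(h)\rangle$ by at most
$$CpM^{-3/4}r=CpM^{-1/8}.$$
Since $\|f_M(h)\|^2\le Mp$, the expected maximum of $|\langle Y,f_M(h)\rangle|$ over the net is at most
$$CL\sqrt{Mp}\,\sqrt{pr^{-2}\log(2r)}\le CLpM^{-1/8}\sqrt{\log M}.$$
Finally, $(x-K)_+=\sum_{i\ge0}f_{2^iK}(x)$, and the terms with $2^iK>Cp^{3/4}$ vanish on $\mathcal H$. Summing the bounds proves the lemma. ∎

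**Theorem 10.** *Suppose Assumption E holds and $k/p\to\rho\in(0,1)$. Let $s$ be uniformly distributed on the vectors in $\{-1,0,1\}^p$ with $k$ nonzero entries. Then the following hold with probability tending to one.*

1. *If $\delta>\delta^*(\rho)$, every $\theta$ with sign pattern $s$ is the unique solution of (14).*
2. *If $\delta<\delta^*(\rho)$, no $\theta$ with sign pattern $s$ solves (14).*

**Proof.** Both parts use an auxiliary LASSO problem with artificial noise. For the Bernoulli law $\mu$,
$$\alpha=\frac{\delta}{1+\xi},\qquad\kappa=\frac{\delta-\alpha}{1-\alpha},\qquad\omega=\frac{1-\delta}{\delta(1-\alpha)^2},\qquad\nu=\frac{\sigma^2}\delta .$$
Put $R=E(S_\eta(\Theta+\tau Z)-\Theta)^2$. Under the first equation in (2) we have $E\phi^2=R-\alpha^2\tau^2$, and so
$$\delta(1-\alpha)^2\big(\tau^2-\Psi(\tau^2)-\nu\big)=(1-\delta)(\delta\tau^2-R)+(\delta-\alpha)^2\tau^2-(1-\alpha)^2\sigma^2 . \tag{15}$$

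*Part 1: reduction.* Let
$$D_s(h)=\sum_{s_j\ne0}s_jh_j+\sum_{s_j=0}|h_j| .$$
Since $\|\theta+h\|_1\ge\|\theta\|_1+D_s(h)$, it suffices to show that $D_s(h)>0$ for all nonzero null vectors $h$. This property is preserved when entries of $s$ are set to zero.

Choose $\rho<\rho_0<\rho_1<1$ with $\delta^*(\rho_1)<\delta$, and define $\zeta_0>\zeta_1$ by $P(|Z|>\zeta_i)=\rho_i$. By the monotonicity just noted, we may replace $s$ by the pattern
$$s_j=\operatorname{sign}(x_j)\mathbf 1(|x_j|>\zeta_0),\qquad x\sim N(0,I_p).$$
If the property fails, let $h=h(s)$ be a null vector with $\|h\|_1=p$ and $D_s(h)\le0$. Otherwise let $h=0$. We must show that $p^{-1}E\|h\|_1\to0$.

*The auxiliary problem.* Let $a>0$ attain the minimum in $\delta^*(\rho_1)$. The first-order condition is $\rho_1a=(1-\rho_1)E(|Z|-a)_+$. Together with $E(|Z|-a)_+^2=P(|Z|>a)-aE(|Z|-a)_+$, it gives
$$\rho_1+(1-\rho_1)P(|Z|>a)=\delta^*(\rho_1)<\delta . \tag{16}$$

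Use the coefficient vector $S_{\zeta_1}(x)$, whose entries are nonzero with probability $\rho_1$. Take a small $\tau>0$, set $\eta=a\tau$, and define $\alpha$ by the first equation in (2). From here on, constants do not depend on $\tau$.

By (16), $\alpha\le\delta^*(\rho_1)$. The risk of soft-thresholding is at most $(1+a^2)\tau^2$, so $R\le\delta^*(\rho_1)\tau^2$. Hence (15) vanishes for some $0<\sigma\le C\tau$. With this $\sigma$, with $\xi=\delta/\alpha-1$, and with $\lambda=\kappa\eta\ge c\tau$, all of (2) holds. The vector $\hat v$ of this LASSO problem has four properties.

- It lies in the row space of $X$, and it is an odd $(C/\tau)$-Lipschitz function of $G=(x,\varepsilon/\sigma)$.
- On the support of $s$ the coefficients have absolute value at least $\zeta_0-\zeta_1$. By Theorem 7, the set $T=\{j:s_j\ne0,\ \hat v_j\ne s_j\}$ satisfies $\limsup_pE|T|/p\le e^{-c/\tau^2}$.
- By (16), one can fix $\gamma$, $c_0=1/2$, and $c_1$ as in Section 3.3, independently of $\tau$. By Lemma 5, $E\mathcal N(\hat v)=o(p)$.
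- By Lemma 5 and part 2 of Proposition 4, $E(1-\gamma-|\hat v_j|)_+\ge c$ for all but $o(p)$ indices. Indeed, the limit is at least $(1-\rho_1)E(1-\gamma-|Z|/a)_+$.

*Excluding the null vector.* Let $K=\tau^{-110}$, and write $h=h'+h''$ with $h''=S_K(h)$. Then $|h'_j|\le K$, and $D_s(h)=D_s(h')+D_s(h'')$. Term by term,
$$D_s(h')-\langle\hat v,h'\rangle\ge\sum_j(1-|\hat v_j|)|h'_j|-3K|T| .$$
Apply Lemma 9 to $\pm h$, with $Y$ equal in turn to $s$, to $(\mathbf 1(s_j=0)-1+\rho_0)_j$, and to $\hat v$. This gives
$$E\big|D_s(h'')-\langle\hat v,h''\rangle-(1-\rho_0)\|h''\|_1\big|\le C\tau^{-1}K^{-1/10}p=C\tau^{10}p .$$
Since $D_s(h)\le0$ and $\langle\hat v,h\rangle=0$, we obtain, for small $\tau$,
$$\limsup_p\frac1pE\Big[\sum_j(1-|\hat v_j|)|h_j'|+\|S_K(h)\|_1\Big]\le C\tau^{10}. \tag{17}$$

Form $\tilde h$ from $h$ by setting to zero the entries with $|\hat v_j|<1-\gamma$ and $|h_j|\le1$. By (17), for large $p$,
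$$E\|X\tilde h\|^2\le E\|h-\tilde h\|^2\le E\|h-\tilde h\|_1\le C\tau^{10}p .$$
The same bound holds for the expected number of indices with $\tilde h_j\ne0$ and $|\hat v_j|<1-\gamma$. Lemma 6 thus applies to $\tilde h$, with $\beta=C\tau^{10}$ and $L=C/\tau$. It yields
$$\limsup_p\frac1p\sum_jE\min(|h_j|,1)\le C\tau^3\log(1/\tau).$$
The vector $h$ does not depend on $\tau$, so the left side is zero. Finally,
$$\|h\|_1\le K\sum_j\min(|h_j|,1)+\|S_K(h)\|_1 ,$$
and (17) gives $\limsup_pp^{-1}E\|h\|_1\le C\tau^{10}$. Letting $\tau\to0$ proves part 1.

*Part 2.* Whether $\theta$ solves (14) depends only on its sign pattern, so take $\theta=s$. Assumption P holds with $P(\Theta=1)=P(\Theta=-1)=\rho/2$ and $P(\Theta=0)=1-\rho$.

If $\tau\to0$ and $\eta/\tau\to a<\infty$, then $R/\tau^2$ tends to the expression minimized in $\delta^*(\rho)$. If $\tau\to0$ and $\eta/\tau\to\infty$, then $R/\tau^2\to\infty$. Hence there are $\tau_1>0$ and $\delta'>\delta$ such that $R\ge\delta'\tau_1^2$ at $\tau=\tau_1$, for every $\eta$.

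Fix $\sigma>0$. For small $\xi$, the number $\alpha$ is close to $\delta$, so (15) is negative at $\tau_1$. By the proof of Proposition 1, it vanishes at some $\tau\in[\tau_1,\tau_+]$. Put $\lambda=\kappa\eta$, which is at most $C\sqrt\xi$ by (4). We have thus found solutions of (2) with $\tau\ge\tau_1$ and with $\sigma+\lambda$ arbitrarily small.

For the corresponding LASSO,
$$\|\Pi(\hat\theta-\theta)\|=\|X^\top\varepsilon-\lambda\hat v\|\le(\sigma+\lambda)\sqrt p$$
with probability tending to one. The vector $\hat\theta-\Pi(\hat\theta-\theta)$ is feasible in (14). Also $\|\hat\theta\|_1=\langle\hat v,\hat\theta\rangle$ and $\Pi\hat v=\hat v$. If $\theta$ solves (14), it follows that
$$\|\theta\|_1\le\|\hat\theta\|_1+(\sigma+\lambda)p\le\langle\hat v,\theta\rangle+2(\sigma+\lambda)p .$$
On the other hand, by Theorem 7,
$$p^{-1}\big(\|\theta\|_1-\langle\hat v,\theta\rangle\big)\ge p^{-1}\#\{j:\theta_j\tilde\theta_j<0\}\to\rho\,\Phi(-1/\tau)\ge\rho\,\Phi(-1/\tau_1).$$
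These inequalities are incompatible when $\sigma+\lambda$ is small. ∎

**Remark 11.** (i) Part 2 uses only that $\Pi$ satisfies Assumption D. Part 1 needs more. Suppose $\Pi$ is block diagonal, with incoherent blocks whose size diverges but is $o(\log p)$. Then Assumption D holds. However, with probability tending to one some block lies entirely in the support of $s$, and unique recovery fails.

(ii) Exceptional sign patterns cannot be avoided. The concatenation of the identity and the Sylvester–Hadamard matrix of order $n=4^r$ satisfies Assumption E, and it has null vectors with only $2\sqrt n$ nonzero entries.

## 6 Conclusion

For deterministic designs satisfying a qualitative incoherence condition, the components of the LASSO have asymptotically the same type of distribution as under an orthogonal design. This holds also when $p>n$. The spectrum of the design determines the effective threshold and variance. The remaining effect of the design is a parameter-dependent displacement, which is invisible in average coverage but distorts the coverage of individual intervals. Under a quantitative incoherence condition, the same analysis shows that the threshold for exact recovery is the Gaussian one.

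The results have limits. Theorem 7 concerns almost all components and almost all signed arrangements of the coefficients. It does not describe a prespecified component, and it does not assert convergence of the mean squared error. Theorem 10 treats real coefficients with random signs, and not the nonnegative, bounded, or complex coefficients also examined by Monajemi et al. (2013). Nonconvex procedures such as SCAD and hard-thresholding are not covered.
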